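\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\CN}{\mathcal N}
\newcommand{\CD}{\mathcal D}
\newcommand{\CV}{\mathcal V}
\newcommand{\Ge}{\epsilon}
\newcommand{\Br}{\bm r}
\newcommand{\Bn}{\bm n}
\newcommand{\Bu}{\bm u}
\newcommand{\Bv}{\bm v}
\newcommand{\BA}{\bm A}
\newcommand{\BO}{\bm\Omega}
\newcommand{\Bet}{\bm\eta}
\newcommand{\Bnu}{\bm\nu}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}
\title{Korn inequalities for generic shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
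We determine the order of the best constant in the first Korn inequality for
an open and dense set of smooth shells. The mid-surface may be any compact
orientable surface, either closed or clamped along its boundary, and its
Gaussian curvature may change sign. The constant is of order $h$, the
thickness, if the curvature is everywhere positive, and of order $h^{4/3}$
otherwise. This proves a conjecture of Grabovsky and Harutyunyan for generic
shells. For negatively curved shells we also identify the exceptions: they are
caused by infinitesimal isometries and by closed asymptotic lines whose return
map has derivative one. Our method is to derive the Korn inequality from the
long-time behavior of the asymptotic lines, and then to show that an
arbitrarily small change of shape makes this behavior simple.
\end{abstract}

\section{Introduction}
\label{sec:1}
The first Korn inequality bounds the gradient of a displacement $\Bu$ by its
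linear strain $e(\Bu)=\sym\nabla\Bu$, once rigid motions have been excluded.
For a shell $\CC_h$ of thickness $h$ and a space $V_h$ of admissible
displacements, the best constant is
\begin{equation}
\label{K}
K(\CC_h)=\inf_{\Bu\in V_h\setminus\{0\}}\frac{\|e(\Bu)\|^2}{\|\nabla\Bu\|^2}.
\end{equation}
It tends to zero with $h$. The rate measures the stiffness of the shell and
bounds from below the loads at which it can buckle \cite{grtr07}. The basic
problem is to read this rate from the shape of the mid-surface.

Grabovsky and Harutyunyan found the rate $h^{3/2}$ for circular cylinders
\cite{grha14}, and then for shells with exactly one vanishing principal
curvature \cite{grha18}. Their motivation was the effect of imperfections of
shape. In \cite{grha18} they conjectured that the rate is $h$ for positive
Gaussian curvature, and $h^{4/3}$ as soon as the curvature is negative on an
open set. Harutyunyan \cite{haru17} obtained both rates for curvature of one
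strict sign and a mid-surface covered by one system of principal coordinates.
Yao removed the coordinate assumption for positive curvature \cite{yao21}. For
negative curvature he replaced it by the assumption that the mid-surface is a
``non-characteristic region'' \cite{yao18}. For curvature of variable sign the
closest results are those of Chen and Yao \cite{chya22,chya26}. They obtain
$h^{4/3}$ for an annulus divided by one parabolic curve into an elliptic part
and a hyperbolic part, the latter swept out by closed non-characteristic
curves.

A shell of arbitrary shape need not have any such structure. It may have many
parabolic curves, with points at which they are tangent to the asymptotic
direction. Its asymptotic lines, which are the characteristics of the membrane
equations, may close up, spiral, or be reflected forever between parabolic
curves. If the shell is closed, there is no edge from which to start an energy
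estimate. Moreover, the conjecture cannot hold without exceptions. A flat
patch gives the rate $h^2$ \cite{grha18}. So does a compactly supported
infinitesimal isometry, and Ghomi, Qiu, Raffaelli and Zhang \cite{gqrz26} have
recently found these on a negatively curved band.

Our goal is to prove that the conjecture is true for an open and dense set of
mid-surfaces of every orientable topological type (Theorem~\ref{th:generic}),
and to describe the exceptions among negatively curved shells
(Theorem~\ref{th:hyp}). The main idea is that an asymptotic line does not have
to reach a clamped edge. It is enough that neighboring lines converge to it. A
wrinkle carried along these lines is then compressed until its bending energy
controls it. We encode this mechanism in an \emph{escape function}, and show
that such a function reduces the sharp Korn inequality to the absence of
infinitesimal isometries.

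The link between escape functions and Morse--Smale dynamics comes from the work
of Colin de Verdi\`ere and Saint-Raymond on internal waves \cite{cvsr20,cv20},
and has a counterpart in Giroux's theory of convex surfaces \cite{giro91}. To
use it we need the asymptotic lines to be Morse--Smale for a dense set of
surfaces. Garcia, Gutierrez and Sotomayor \cite{ggs99} studied the structural
stability of asymptotic lines, but we know of no reference for density. It does
not follow from Peixoto's theorem \cite{peix62}, since we may perturb only the
surface, and a bump on the surface deflects both families of lines, in general
to both sides. In Section~\ref{sec:5} we construct bumps that deflect all lines
to the same side, and then adapt Peixoto's argument.

\section{Preliminaries}
\label{sec:2}
All mid-surfaces are $C^\infty$, compact, connected, oriented and embedded in
$\R^3$. Such a surface with boundary is part of a closed one: enlarge it
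slightly, thicken it on one side, and round off the boundary of the resulting
solid. We therefore fix a closed surface $M$, an embedding $\Br:M\to\R^3$ with
unit normal $\Bn$, and a set $S$ which is either $M$ or a subsurface with
smooth boundary. The shell is
\[
\CC_h=\{\Br(q)+t\Bn(q):\ q\in S,\ |t|<h/2\}.
\]
If $\partial S\ne\emptyset$, then $V_h$ consists of the fields in
$H^1(\CC_h;\R^3)$ that vanish over $\partial S$. We extend them by zero to the
shell over $M$. If $S=M$, then $V_h$ consists of the fields for which $\Bu$ and
the skew part of $\nabla\Bu$ have mean zero.

We write $\|\cdot\|$ for the $L^2$ norm on the shell over $M$ divided by
$\sqrt h$, and $\|\cdot\|_s$ for the norm of $H^s(M)$. Positive constants $c,C$
do not depend on $h$ or on the displacement, and $h$ is always small. The symbol
$\asymp$ denotes a two-sided bound with such constants. If $\Bu\in V_h$, or if
$\Bu$ vanishes over a fixed open subset of $M$, then
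\begin{equation}
\label{modA}
\|\nabla\Bu\|\le C\|\nabla\Bu-\BA\|\quad\text{for every constant skew matrix }\BA.
\end{equation}

Let $g$ be the metric of $M$, $b=d\Bn\cdot d\Br$ its second fundamental form,
$\kappa$ its Gaussian curvature, and $\cof b=(\tr b)g-b$. A displacement of the
mid-surface is written $\Bv=W+w\Bn$ with $W$ tangent. Its membrane strain is
\[
\gamma(\Bv)=\sym(d\Br\cdot d\Bv)=\sym\nabla W+wb.
\]
The operator $\sym\nabla$ has injective symbol, so for $s\ge0$
\begin{equation}
\label{W}
\|W\|_{s+1}\le C(\|\gamma(\Bv)\|_s+\|\Bv\|_s).
\end{equation}
Put $\CD\gamma=\Delta\tr\gamma-\Div\Div\gamma$. The Ricci identity gives
$\CD(\sym\nabla W)=-\Div(\kappa W)$, and the Codazzi equations give
$\Div\cof b=0$. Hence we have the linearized Gauss equation
\begin{equation}
\label{gauss}
Lw:=\Div\big((\cof b)\nabla w\big)=\CD\gamma(\Bv)+\Div(\kappa W).
\end{equation}
The space of admissible infinitesimal isometries is
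\[
\CN(S)=\{\Bv\in H^1(M;\R^3):\ \gamma(\Bv)=0,\ \Bv=0\text{ outside }S\}.
\]
As is customary in shell theory, we call $S$ \emph{inhibited} if $\CN(S)$
contains only infinitesimal rigid motions. When $\partial S\neq\emptyset$ this
means $\CN(S)=\{0\}$.

The principal symbol of $-L$ is $p(q,\xi)=(\cof b)(\xi,\xi)$. It vanishes
exactly when $\ker\xi$ is an asymptotic direction. We write
$H_pa=\{p,a\}=\partial_\xi p\cdot\partial_qa-\partial_qp\cdot\partial_\xi a$.
An \emph{escape function} for $S$ is a smooth real function $a$ on
$T^*M\setminus0$, positively homogeneous of degree one in $\xi$, such that
\begin{equation}
\label{escape}
\{p,a\}(q,\xi)>0\quad\text{whenever }q\in S,\ \xi\ne0,\ p(q,\xi)=0.
\end{equation}
If $\kappa>0$ on $S$, this condition is empty.

Let $\Sigma=\{(q,\xi):|\xi|=1,\ p=0\}$. Where $dp\ne0$ this is a smooth
surface, oriented as the boundary of $\{p>0\}$ in the unit cotangent bundle.
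The field $|\xi|^{-1}H_p$ is tangent to the cone $\{p=0\}$ and commutes with
dilations, so it induces a field $X$ on $\Sigma$, with flow $\varphi_t$. Along
the orbit of $z\in\Sigma$ the length $s=|\xi|$ is multiplied in time $t$ by
\[
c_t(z)=\exp\int_0^t\zeta(\varphi_{t'}z)\,dt',\qquad
\zeta=|\xi|^{-2}\{p,|\xi|\}.
\]
The Liouville measure $dq\,d\xi/dp$ on the cone is invariant under dilations,
and so has the form $s^{-1}ds\,\omega$ with an area form $\omega$ on $\Sigma$.
It is preserved by $H_p$. Thus $s^{-1}H_p$ preserves $ds\,\omega$, which means
that
\begin{equation}
\label{div}
\zeta=-\Div_\omega X.
\end{equation}
At a zero of $X$ the field $H_p$ is radial and nonzero, so $\zeta\neq0$ there.
The involution $\iota(q,\xi)=(q,-\xi)$ preserves the orientation of $\Sigma$
and sends $X$ to $-X$.

Over $\{\kappa<0\}$ the surface $\Sigma$ is a four-sheeted covering, $X$ has no
zeros, and its orbits project onto the asymptotic lines. We call a closed orbit
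of $X$, or a closed asymptotic line in $\{\kappa<0\}$, \emph{neutral} if its
return map has derivative $1$, and \emph{hyperbolic} otherwise. The logarithm
of this derivative is the integral of $\Div_\omega X$ over a period.

\section{Main results}
\label{sec:3}
Our main theorem gives the Korn constant of a generic shell.

\begin{theorem}
\label{th:generic}
Let $S$ be a compact connected orientable surface, with or without boundary.
There is a set of embeddings of $S$ in $\R^3$, open and dense in the $C^\infty$
topology, for each of which one of the following holds:
\begin{enumerate}
\item[(i)] $\kappa>0$ on $S$, and $K(\CC_h)\asymp h$;
\item[(ii)] $\kappa<0$ somewhere on $S$, and $K(\CC_h)\asymp h^{4/3}$.
\end{enumerate}
\end{theorem}

For negative curvature we can say which shells are exceptional.

\begin{theorem}
\label{th:hyp}
Suppose that $\kappa<0$ on $S$.
\begin{enumerate}
\item[(i)] If the interior of $S$ contains a neutral closed asymptotic line,
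then $K(\CC_h)\le Ch^{3/2}$.
\item[(ii)] If $S$ contains no neutral closed asymptotic line, then
$K(\CC_h)\asymp h^{4/3}$ when $S$ is inhibited, and $K(\CC_h)\asymp h^2$ when
it is not.
\item[(iii)] If $S$ is simply connected, then $K(\CC_h)\asymp h^{4/3}$.
\end{enumerate}
\end{theorem}

Thus, apart from the borderline case of a neutral line touching $\partial S$,
a negatively curved shell has the rate $h^{4/3}$ if and only if it is inhibited
and all its closed asymptotic lines are hyperbolic. The lower bounds in both
theorems come from one criterion, which makes no assumption on the sign of
$\kappa$.

\begin{theorem}
\label{th:escape}
Suppose that $S$ has an escape function. Then $\CN(S)$ is finite dimensional
and consists of smooth fields. If $S$ is not inhibited, then
$K(\CC_h)\asymp h^2$. If $S$ is inhibited, then
\begin{equation}
\label{korn}
\|\nabla\Bu\|^2\le Ch^{-4/3}\|e(\Bu)\|^2\quad\text{for all }\Bu\in V_h,
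\end{equation}
and $h^{-4/3}$ can be replaced by $h^{-1}$ if in addition $\kappa>0$ on $S$.
\end{theorem}

The upper bounds are given by the next theorem. Parts (i) and (ii) are
essentially known \cite{tosm01,haru17,yao18,yao21}. We include them because one
construction gives all three parts.

\begin{theorem}[Test fields]~
\label{th:ansatz}
\begin{enumerate}
\item[(i)] For every $S$ we have $K(\CC_h)\le Ch$.
\item[(ii)] If $\kappa<0$ somewhere on $S$, then $K(\CC_h)\le Ch^{4/3}$.
\item[(iii)] If the interior of $S$ contains a neutral closed asymptotic line
on which $\kappa<0$, then $K(\CC_h)\le Ch^{3/2}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Neutral lines exist. Let $\bm\rho(x)$ be a closed embedded curve, parametrized
by arc length, with nonvanishing curvature, nonvanishing torsion $\tau$, and
principal normal $\bm N$. The narrow band $\bm\rho(x)+y\bm N(x)$ has
$\kappa<0$. Its asymptotic lines, other than the rulings, satisfy
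$y'=-(\tau'/2\tau)y+O(y^2)$, so its central line is neutral. See \cite{gqrz26}
for more on ruled bands with closed asymptotic lines.
\end{remark}

\begin{remark}
By Theorem~\ref{th:generic}, a generic imperfection of a clamped cylinder or
cone, however small, changes the exponent $3/2$ to $4/3$ or $1$. Here the
imperfection is fixed as $h\to0$, and the constants depend on it. We make no
claim about imperfections that shrink with $h$.
\end{remark}

\section{Proofs of Theorems~\ref{th:generic}--\ref{th:escape}}
\label{sec:4}
We first pass from the shell to its mid-surface and prove an interpolation
inequality there. We then construct escape functions, and finally remove the
infinitesimal isometries by a perturbation. The proofs of Theorem~\ref{th:MS}
below and of Theorem~\ref{th:ansatz} are postponed to Sections~\ref{sec:5}
and~\ref{sec:6}.

\subsection{Reduction to the mid-surface}
We use the standard approximation by rigid motions on cells of size $h$, as in
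\cite{kovo85,fjm02}.

\begin{lemma}
\label{lem:reduce}
We always have $K(\CC_h)\ge ch^2$. Moreover, there is a linear map
$\Bu\mapsto\Bv$ from $H^1$ fields on the shell over $M$ to smooth fields on $M$
such that
\begin{equation}
\label{reduce}
\|\gamma(\Bv)\|_0+h\|\Bv\|_2\le C(\|e(\Bu)\|+h\|\Bv\|_1),\qquad
\|\nabla\Bu\|\le C(\|e(\Bu)\|+\|\Bv\|_1).
\end{equation}
It sends a rigid motion to its restriction to $M$. If $\Bu\in V_h$, then $\Bv$
vanishes outside the $Ch$-neighborhood of $S$.
\end{lemma}

\begin{proof}
Cover $M$ by discs $U_i$ of radius $h$ with bounded overlap, carrying a
partition of unity with $|\nabla^k\chi_i|\le Ch^{-k}$ for $k\le2$. Let $B_i$ be
the part of the shell over the concentric disc of radius $3h$. After rescaling,
the $B_i$ are uniformly Lipschitz. Let $\BA_i$ be the mean of the skew part of
$\nabla\Bu$ on $B_i$. Let $\bm\rho_i$ be the rigid motion with gradient $\BA_i$
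and the same mean on $B_i$ as $\Bu$. The Korn and Poincar\'e inequalities give
\[
\int_{B_i}\big(|\nabla\Bu-\BA_i|^2+h^{-2}|\Bu-\bm\rho_i|^2\big)\le Ch^3e_i^2,
\qquad e_i^2:=h^{-3}\int_{B_i}|e(\Bu)|^2.
\]
If $U_i$ meets $U_j$, then $B_i\cap B_j$ contains a ball of radius $ch$. Hence
$|\BA_i-\BA_j|+h^{-1}|\bm\rho_i-\bm\rho_j|\le C(e_i+e_j)$ on $B_i$. Put
$\Bv=\sum\chi_j\bm\rho_j(\Br)$ and $\BA=\sum\chi_j\BA_j$. Subtracting
$\bm\rho_i(\Br)$ and $\BA_i$ from these sums, we find on $U_i$
\[
|d\Bv-\BA_id\Br|+h|\nabla^2\Bv-\BA_i\nabla^2\Br|+|\BA-\BA_i|+h|d\BA|
\le C\sum_{U_j\cap U_i\ne\emptyset}e_j.
\]
Since $\BA_i$ is skew, $\sym(d\Br\cdot\BA_id\Br)=0$ and
$|\BA_i|\le C|\BA_id\Br|$. Also $\sum h^2e_i^2\le C\|e(\Bu)\|^2$. Summation over
$i$ gives (\ref{reduce}), as well as
$\|\nabla\Bu-\BA\|+h\|d\BA\|_0\le C\|e(\Bu)\|$. The last bound, the Poincar\'e
inequality for $\BA$, and (\ref{modA}) give $K(\CC_h)\ge ch^2$.
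\end{proof}

In the other direction we use the Kirchhoff--Love extension $\Bu=\Bv+t\bm m$ of
a smooth field $\Bv$, where $\bm m$ is the tangent field with
$\bm m\cdot d\Br=-\Bn\cdot d\Bv$. Define a matrix field $\bm G$ by
$\bm Gd\Br=d\Bv$ and $\bm G\Bn=\bm m$. The only nonzero block of $\sym\bm G$ is
$\gamma(\Bv)$, and therefore
\begin{equation}
\label{KL}
\|\nabla\Bu-\bm G\|\le Ch\|\Bv\|_2,\qquad
\|e(\Bu)\|\le C(\|\gamma(\Bv)\|_0+h\|\Bv\|_2).
\end{equation}

\subsection{The inequality on the mid-surface}
The next lemma is a positive commutator estimate. It uses the symbol calculus
and G\aa rding's inequality for pseudodifferential operators
\cite[Section~18.1]{horm85}.

\begin{lemma}
\label{lem:comm}
Suppose that $S$ has an escape function. Then $S$ has a neighborhood $U$ with
the following property. Let $k\ge0$ be an integer, and let $w\in H^1\cap H^k$
be supported in $U$, with $Lw\in H^k$. Then $w\in H^{k+1}$ and
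\begin{equation}
\label{comm}
\|w\|_{k+1}\le C_k(\|Lw\|_k+\|w\|_k).
\end{equation}
For each $k$ the constant is uniform over embeddings close to $\Br$.
\end{lemma}

\begin{proof}
Choose neighborhoods $U\Subset U'$ of $S$ such that (\ref{escape}) holds over
$\overline{U'}$. The operator $P=-L$ is symmetric. Let $A$ be a symmetric
operator of order one with principal symbol $a$. Let $B$ be an operator of
order one with real symbol $\beta$, and suppose that for some $\Lambda$
\begin{equation}
\label{pos}
\{p,a\}+2a\beta+\Lambda p^2|\xi|^{-2}\ge c|\xi|^2
\quad\text{over }U',\text{ for }|\xi|\ge1.
\end{equation}
For smooth $f$ we have
\[
2\,\mathrm{Im}\,((P+iB)f,Af)=(i[P,A]f,f)+2\,\mathrm{Re}\,(Bf,Af),
\]
and $i[P,A]$ has principal symbol $\{p,a\}$. If $f$ is supported in a fixed
compact subset of $U'$, G\aa rding's inequality gives
\[
c\|f\|_1^2\le2\,\mathrm{Im}\,((P+iB)f,Af)+C\|Pf\|_{-1}^2+C\|f\|_0^2.
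\]
Since $\|Bf\|_{-1}\le C\|f\|_0$, it follows that
\begin{equation}
\label{PB}
\|f\|_1\le C(\|(P+iB)f\|_0+\|f\|_0).
\end{equation}
By Friedrichs' mollifier lemma this extends to $f\in H^1$ with $Pf\in L^2$.
For $B=0$, condition (\ref{pos}) follows from (\ref{escape}) by homogeneity and
compactness. This proves the case $k=0$.

For $k\ge1$ and $0<\Ge\le1$ put
\[
\rho=(a^2+\delta|\xi|^2)^{1/2},\qquad m_\Ge=\frac{\rho^k}{1+\Ge\rho},\qquad
\beta_\Ge=\frac{\{p,m_\Ge\}}{m_\Ge}
=\Big(k-\frac{\Ge\rho}{1+\Ge\rho}\Big)\frac{\{p,\rho\}}{\rho}.
\]
The factor in parentheses lies in $[0,k]$. On $\{p=0\}$ over $\overline{U'}$,
\[
\frac{a\{p,\rho\}}{\rho}
=\frac{a^2\{p,a\}+\delta a|\xi|\{p,|\xi|\}}{a^2+\delta|\xi|^2}
\ge-C\sqrt\delta\,|\xi|^2.
\]
So if we fix $\delta$ small and then $\Lambda$ large, (\ref{pos}) holds for
$\beta_\Ge$ uniformly in $\Ge$.

Let $E_\Ge$ and $B_\Ge$ be operators with symbols $m_\Ge$ and $\beta_\Ge$, cut
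off near $\xi=0$, and with kernels supported near the diagonal. They form
bounded families of orders $k$ and $1$. By the choice of $\beta_\Ge$, the family
$(P+iB_\Ge)E_\Ge-E_\Ge P$ is bounded of order $k$. Each individual $E_\Ge$ has
order $k-1$, so (\ref{PB}) applies to $f=E_\Ge w$. It gives
$\|E_\Ge w\|_1\le C(\|Lw\|_k+\|w\|_k)$. Letting $\Ge\to0$ and using the
ellipticity of $\rho^k$, we obtain (\ref{comm}).

The same $a$ serves for nearby embeddings, and each constant depends on
finitely many derivatives of $\Br$. This gives the uniformity.
\end{proof}

The following inequality takes the place of the ``first-and-a-half'' Korn
inequality of \cite{grha18}.

\begin{lemma}
\label{lem:interp}
Let $j=2$ if $S$ has an escape function, or $j=1$ if $\kappa>0$ on $S$. For all
smooth $\Bv$ supported in a small fixed neighborhood of $S$, and all
$0<\lambda\le1$,
\begin{equation}
\label{interp}
\|\Bv\|_1\le C\big(\lambda^{-j}\|\gamma(\Bv)\|_0+\lambda\|\Bv\|_2+\|\Bv\|_0\big).
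\end{equation}
\end{lemma}

\begin{proof}
By (\ref{W}) we need only estimate $w$. For $f$ supported in a suitable
neighborhood $U$ of $S$ we have
\begin{equation}
\label{apriori}
\|f\|_1\le C(\|Lf\|_{j-2}+\|f\|_0),
\end{equation}
by Lemma~\ref{lem:comm} if $j=2$, and by ellipticity if $j=1$. Let
$J=(1-\lambda^2\Delta)^{-1}$. The spectral theorem gives
\[
\|Jf\|_{s+i}\le C\lambda^{-i}\|f\|_s\quad(0\le i\le2),\qquad
\|w-Jw\|_1\le C\lambda\|w\|_2.
\]
Fix $\chi\in C_c^\infty(U)$ equal to $1$ near the supports of the fields under
consideration. Then
\[
L(\chi Jw)=\chi JLw+\lambda^2\chi J[L,\Delta]Jw+[L,\chi](Jw-w).
\]
The operator $[L,\Delta]$ has order three and $[L,\chi]$ has order one. Hence
the last two terms are bounded in $L^2$ by $C\lambda\|w\|_2$. By (\ref{gauss})
and (\ref{W}),
\[
\|JLw\|_{j-2}\le C(\lambda^{-j}\|\gamma(\Bv)\|_0+\|\Bv\|_0).
\]
Now apply (\ref{apriori}) to $f=\chi Jw$ and use $w-f=\chi(w-Jw)$.
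\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:escape}]
Let $\Bv\in\CN(S)\cap H^k$. Then $W\in H^{k+1}$ by (\ref{W}), so $Lw\in H^k$ by
(\ref{gauss}). Lemma~\ref{lem:comm} gives $\|\Bv\|_{k+1}\le C\|\Bv\|_k$. Thus
$\Bv$ is smooth, and
\begin{equation}
\label{kernel}
\|\Bv\|_2\le C\|\Bv\|_0\quad\text{on }\CN(S),
\end{equation}
uniformly over nearby embeddings. In particular $\dim\CN(S)<\infty$. If
$\Bv\in\CN(S)$ is not a rigid motion, then the field $\bm G$ in (\ref{KL}) is
not constant, and (\ref{KL}) gives $K(\CC_h)\le Ch^2$. The opposite bound is in
Lemma~\ref{lem:reduce}.

Now let $S$ be inhibited, and put $\lambda=h^{1/(j+1)}$. We must show that
$K(\CC_h)\ge c\lambda^{2j}$. Otherwise there are $h\to0$ and nonzero
$\Bu^h\in V_h$ with $\|e(\Bu^h)\|=o(\lambda^j)\|\nabla\Bu^h\|$. Let $\Bv^h$ be
given by Lemma~\ref{lem:reduce}. If $S=M$, we add a rigid motion to $\Bu^h$ so
that $\Bv^h$ is $L^2$-orthogonal to all rigid motions. This does not decrease
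$\|\nabla\Bu^h\|$. By the second inequality in (\ref{reduce}) we may normalize
$\|\Bv^h\|_1=1$, and then $\|e(\Bu^h)\|=o(\lambda^j)$. Since
$\lambda=h\lambda^{-j}$, inequalities (\ref{interp}) and (\ref{reduce}) yield
\[
1\le C\big(\lambda^{-j}\|e(\Bu^h)\|+\lambda+\|\Bv^h\|_0\big)=o(1)+C\|\Bv^h\|_0.
\]
A subsequence of $\Bv^h$ therefore converges weakly in $H^1$ and strongly in
$L^2$ to some $\Bv\neq0$. By Lemma~\ref{lem:reduce}, $\Bv\in\CN(S)$. If $S=M$,
then $\Bv$ is also orthogonal to the rigid motions. In either case $S$ is not
inhibited, a contradiction.
\end{proof}

\subsection{Construction of escape functions}
The next lemma is a variant of the existence results in \cite{cv20,giro91}. We
prove it by duality, in the manner of Sullivan \cite{sull76}.

\begin{lemma}
\label{lem:escape}
Let $\Sigma_S$ be the part of $\Sigma$ over $S$, and suppose that $dp\ne0$ on
$\Sigma_S$. Suppose that every complete orbit of $X$ contained in $\Sigma_S$
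has one of the following properties:
\begin{enumerate}
\item[(a)] it is a zero or a hyperbolic closed orbit;
\item[(b)] as $t\to+\infty$ it tends to a hyperbolic sink or to an attracting
hyperbolic closed orbit;
\item[(c)] it has property (b) for the field $-X$.
\end{enumerate}
Then $S$ has an escape function.
\end{lemma}

\begin{proof}
By (\ref{div}), and since $\zeta\ne0$ at the zeros of $X$, in each of the three
cases
\begin{equation}
\label{growth}
c_t(z)+c_{-t}(z)\to\infty\quad\text{as }t\to\infty
\end{equation}
for every point $z$ of the orbit. It suffices to find a smooth $f$ with
$Xf+\zeta f>0$ on $\Sigma_S$. Indeed, we can then extend $f$ to the unit
cotangent bundle and take $a=|\xi|f(q,\xi/|\xi|)$.

Suppose there is no such $f$. By the Hahn--Banach theorem there is a probability
measure $\mu$ on $\Sigma_S$ with $\int(Xf+\zeta f)\,d\mu=0$ for all smooth $f$.
Cut off $X$ and $\zeta$ outside a neighborhood of $\Sigma_S$, so that the flow
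is complete. The function $f_t=c_t\cdot(f\circ\varphi_t)$ satisfies
$\partial_tf_t=Xf_t+\zeta f_t$. Hence $\int f_t\,d\mu$ does not depend on $t$.
Taking $f\ge0$ with zero set $\Sigma_S$, we see that the orbit of $\mu$-almost
every point stays in $\Sigma_S$. Taking $f=1$, we get
$\int(c_t+c_{-t})\,d\mu=2$. By Fatou's lemma this contradicts (\ref{growth}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hyp}]
Part (i) is contained in Theorem~\ref{th:ansatz}.

For (ii) we use Schwartz's theorem \cite{schw63}: a compact minimal set of a
$C^2$ flow on a surface is a zero, a closed orbit, or a whole component which is
a torus. There are no zeros in $\Sigma_S$. A closed component of $\Sigma$ lying
in $\Sigma_S$ would cover all of $M$, which is impossible since $\kappa>0$
somewhere on $M$. So the $\omega$-limit set of a complete orbit in $\Sigma_S$
contains a closed orbit, which is hyperbolic by assumption. Either it is the
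given orbit, or it is attracting and the given orbit tends to it.
Lemma~\ref{lem:escape} applies, and (ii) follows from Theorems~\ref{th:escape}
and~\ref{th:ansatz}.

In case (iii), $S$ is a disc. On a slightly larger disc the asymptotic
directions are spanned by nonvanishing fields $\tau_1,\tau_2$. By the
Poincar\'e--Bendixson and index theorems, each of their orbits leaves a
neighborhood of $S$ in both directions. In particular there are no closed
asymptotic lines, and it remains to show that $S$ is inhibited.

Transport nonnegative densities along finitely many flow tubes of $\tau_i$
that cover $S$ and end outside it. Their sum is a positive multiple of $\tau_i$
that is divergence free near $S$. Its stream function is a first integral of
$\tau_i$ without critical points. The two first integrals $x,y$ are asymptotic
coordinates near every point of $S$. For $\Bv\in\CN(S)$, the equations
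$\gamma_{11}=\gamma_{22}=0$ read
\[
\partial_xW_1=\Gamma_{11}^kW_k,\qquad\partial_yW_2=\Gamma_{22}^kW_k,
\]
where $\Gamma_{ij}^k$ are the Christoffel symbols. The level curves of $x+y$
are non-characteristic for this hyperbolic system. If $W\not\equiv0$, take a
point where $x+y$ attains its maximum on the support of $W$. By uniqueness in
the Cauchy problem $W$ vanishes near this point, which is absurd. So $W=0$,
and then $wb=0$ gives $w=0$.
\end{proof}

\subsection{Conclusion of the proof}
We call $X$ \emph{Morse--Smale} if its zeros and closed orbits are hyperbolic,
every $\alpha$- or $\omega$-limit set is a zero or a closed orbit, and no
nonconstant orbit tends to saddles in both directions.

\begin{theorem}
\label{th:MS}
The embeddings of $M$ for which $dp\ne0$ on $\Sigma$ and $X$ is Morse--Smale
are dense in the $C^\infty$ topology.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:generic}]
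First let $S=M$. The set $\mathcal E$ of embeddings that have an escape function
is open. It is dense by Theorem~\ref{th:MS} and Lemma~\ref{lem:escape}. By
(\ref{kernel}), $\dim\CN(M)$ is upper semicontinuous on $\mathcal E$. So the
inhibited embeddings form an open subset $\mathcal E_0$ of $\mathcal E$.

We show that $\mathcal E_0$ is dense by testing with a self-stress, a device
familiar from the rigidity of frameworks \cite{cowh96}. Every nonempty open
subset of $\mathcal E$ has a nonempty open subset on which $\dim\CN(M)$ is
constant. In the latter choose an embedding $\Br$ whose image contains no
straight segment. This is possible by transversality: tangent lines depend on
three parameters, while the vanishing along such a line of the derivatives of
orders $2,3,4,5$ of the height function imposes four independent conditions.

Let $\Bv\in\CN(M)$. Then $d\Bv=\BO\times d\Br$ with a smooth field $\BO$. In
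oriented local coordinates
$\BO_{,1}\times\Br_{,2}=\BO_{,2}\times\Br_{,1}$. This says that $d\BO$ is
tangential, and that the tensor density $\sigma$ defined by
\[
\sigma^{1j}\Br_{,j}=-\BO_{,2},\qquad\sigma^{2j}\Br_{,j}=\BO_{,1}
\]
is symmetric. It satisfies
\begin{equation}
\label{stress}
(\sigma^{ij}\Br_{,j})_{,i}=0.
\end{equation}
Fix a smooth $\Bet:M\to\R^3$ and consider the embeddings $\Br+\Ge\Bet$. By
(\ref{kernel}), $L^2$-orthonormal bases of their spaces $\CN(M)$ converge in
$H^1$ along a sequence $\Ge\to0$. Since the dimension is constant, the limit is
a basis of $\CN(M)$ for $\Br$. Thus there are $\Bv^\Ge\to\Bv$ in $H^1$ with
\[
\sym(d\Br\cdot d\Bv^\Ge)+\Ge\sym(d\Bet\cdot d\Bv^\Ge)=0.
\]
Multiply by $\sigma$ and integrate over $M$. The first term drops out by
(\ref{stress}). Dividing by $\Ge$ and passing to the limit, we get
$\int_M\sigma^{ij}\Bet_{,i}\cdot\Bv_{,j}=0$. As $\Bet$ is arbitrary,
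\[
0=(\sigma^{ij}\Bv_{,j})_{,i}=\BO_{,i}\times\sigma^{ij}\Br_{,j}
=-2(\det\sigma)\,\Br_{,1}\times\Br_{,2}.
\]
Near a point where $\sigma\neq0$ we thus have $\sigma=\pm\tau\otimes\tau$ with
a smooth nonzero field $\tau$. Equation (\ref{stress}) then says that
$\partial_\tau^2\Br$ is parallel to $\partial_\tau\Br$. So the integral curves
of $\tau$ are straight, which was excluded. Hence $\sigma=0$, $\BO$ is constant,
and $\Bv$ is a rigid motion. This proves that $\mathcal E_0$ is dense.

If $S$ has a boundary, consider the embeddings of $S$ that extend to a member
of $\mathcal E_0$ for some closed surface $M\supset S$. They are dense by the
above. They form an open set, because a small perturbation on $S$ extends to a
small perturbation on $M$. For each of them $S$ has an escape function and is
inhibited.

In both cases we finally require $\min_S\kappa\ne0$. This condition is open. It
is also dense, since at a zero of $\kappa$ a small change of the $2$-jet makes
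$\kappa$ negative. The theorem now follows from Theorems~\ref{th:escape}
and~\ref{th:ansatz}.
\end{proof}

\section{Asymptotic lines of a generic surface}
\label{sec:5}
This section contains the proof of Theorem~\ref{th:MS}.

\subsection{One-sided perturbations}
Let $(x,y)$ be asymptotic coordinates centered at a point where $\kappa<0$. Then
\[
\Br_{,xx}=\alpha_1\Br_{,x}+\beta_1\Br_{,y},\qquad
\Br_{,yy}=\beta_2\Br_{,x}+\alpha_2\Br_{,y},
\]
and the vectors $\Br_{,x},\Br_{,y},\Br_{,xy}$ are independent. Let $\Bnu$ be the
vector whose scalar products with them are $(0,0,1)$. We perturb $\Br$ to
$\Br+\Ge\Bet$, where $\Bet=\phi\Br_{,xy}$ and $\phi$ is supported in a square
$Q=[-\delta,\delta]^2$. Linearizing $\det(\Br_{,x},\Br_{,y},\Br_{,xx})$, we find
that the perturbed lines of the first family have slope
\[
\frac{dy}{dx}=\Ge s_1+O(\Ge^2),\qquad
s_1=-\tfrac12\Bnu\cdot(\Bet_{,xx}-\alpha_1\Bet_{,x}-\beta_1\Bet_{,y}).
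\]
The scalar products of $\Bnu_{,x}+\alpha_1\Bnu$ with the three vectors are
$(0,-1,0)$. Hence those of its $x$-derivative are
$(\beta_1,0,\beta_{1,y}+\beta_1\alpha_2)$. Those of $\Bnu_{,y}$ are
$(-1,0,-\alpha_2)$. Therefore
\[
\Bnu_{,xx}+(\alpha_1\Bnu)_{,x}+\beta_1\Bnu_{,y}=\beta_{1,y}\Bnu.
\]
Integrating $s_1$ by parts in $x$, and arguing symmetrically for the second
family, we obtain the first-order deflections of the two families across $Q$:
\[
T_1\phi(y)=\frac12\int(\beta_1\phi_{,y}-\beta_{1,y}\phi)\,dx,\qquad
T_2\phi(x)=\frac12\int(\beta_2\phi_{,x}-\beta_{2,x}\phi)\,dy.
\]

We want to prescribe both. Following Gromov's method for underdetermined linear
equations \cite[Section~2.3.8]{grom86}, we look for a differential left inverse
of the adjoint. For functions $m_1(y)$ and $m_2(x)$,
\begin{equation}
\label{adjoint}
\int m_1T_1\phi\,dy+\int m_2T_2\phi\,dx=-\frac12\iint\phi E\,dx\,dy,
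\end{equation}
where
\[
E=\beta_1m_1'+2\beta_{1,y}m_1+\beta_2m_2'+2\beta_{2,x}m_2.
\]
Let $\Wr_x$ and $\Wr_y$ denote Wronskians in $x$ and in $y$. Since $m_1$ does
not depend on $x$,
\[
\Wr_x(\beta_1,\beta_{1,y},E)=\sum_{k=0}^3d_k(x,y)\,m_2^{(k)}(x),
\]
with coefficients $d_k$ that are cubic in $\beta_1,\beta_2$ and their
derivatives. Since $m_2$ does not depend on $y$,
\[
\Wr_y\big(\Wr_x(\beta_1,\beta_{1,y},E),d_1,d_2,d_3\big)=\Theta_2m_2,\qquad
\Theta_2:=\Wr_y(d_0,d_1,d_2,d_3).
\]
Define $\Theta_1$ by exchanging the roles of the two families. We call a point
of $M$ \emph{good} if $\kappa<0$ there and $\Theta_1\Theta_2\ne0$ there in some
asymptotic coordinates. This condition is open in the point and in the
embedding. Near a good point there are linear differential operators $R_1,R_2$
such that $R_iE=m_i$ for all $m_1,m_2$.

\begin{lemma}
\label{lem:twist}
Let $Q$ be a small square centered at a good point, and let
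$\psi(t)=\exp(-1/(\delta^2-t^2))$ for $|t|<\delta$, extended by zero. For any
signs $\varsigma_1,\varsigma_2$ there is a smooth $\phi$ supported in $Q$ such
that the transition maps of the two families across $Q$ are
\[
H^i_\Ge(t)=t+\varsigma_i\Ge\psi(t)(1+O(\Ge)),\qquad i=1,2,
\]
uniformly in $|t|\le\delta$.
\end{lemma}

\begin{proof}
Take $\vartheta\in C_c^\infty(-\delta,\delta)$ with integral $1$, and set
\[
\phi=-2\varsigma_1R_1^*\big(\vartheta(x)\psi(y)\big)
-2\varsigma_2R_2^*\big(\psi(x)\vartheta(y)\big).
\]
By (\ref{adjoint}), $T_i\phi=\varsigma_i\psi$. It remains to control the errors
where $\psi$ is small.

Let $\Psi=\psi^{2/3}$, a Lipschitz function. Every derivative of $\psi$ is
$O(\Psi)$, and $\Psi$ is bounded below on the support of $\vartheta$. So every
derivative of $\phi$ is $O(\min(\Psi(x),\Psi(y)))$. The slope of the first
family is therefore $\Ge s_1+O(\Ge^2\Psi(y)^2)$, with
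$|s_1|+|s_{1,y}|\le C\Psi(y)$. By Gronwall's inequality, the line entering $Q$
at height $t$ satisfies $|y-t|\le C\Ge\Psi(t)$. In this range
$\Psi(y)\le C\Psi(t)$. Hence
\[
H^1_\Ge(t)=t+\Ge T_1\phi(t)+O(\Ge^2\Psi(t)^2),
\]
and $\Psi^2\le\psi$. The second family is treated in the same way.
\end{proof}

Over $Q$ there are four flow boxes of $X$, two for each family. The two boxes of
one family are exchanged by $\iota$. Their orbits cross $Q$ in opposite
directions and are deflected in opposite directions, since their transition maps
are inverse to each other. As $\iota$ preserves orientation, the deflection is
to the same side, left or right, in both boxes. We can therefore choose the
signs so that it is to the left in all four boxes for $\Ge>0$. We call this
perturbation a \emph{left twist}. Right twists are defined in the same way.

In a box of the first family, replace the perturbed orbits by the curves
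$y=t+\varpi(x)(H^1_\Ge(t)-t)$, where $\varpi$ increases from $0$ to $1$ and is
constant near $\pm\delta$. Do likewise for the second family. The transition
maps are unchanged. Thus, up to a diffeomorphism and a change of time, a left
twist produces a smooth family of fields $X_\Ge$ on the fixed surface $\Sigma$,
with $X_0=X$ and the following properties:
\begin{itemize}
\item $X_\Ge=X$ outside the four boxes, and $X_\Ge$ has no zeros in them;
\item $X_\Ge$ never points to the right of $X$;
\item an orbit crossing the interior of a box is moved strictly to the left, by
the amount given in Lemma~\ref{lem:twist}.
\end{itemize}

\subsection{Every orbit can be twisted}
\begin{lemma}
\label{lem:good}
There is an open dense set $\mathcal A$ of embeddings for which $dp\ne0$ on
$\Sigma$, the zeros of $X$ are hyperbolic, and every nonconstant orbit passes
over a good point.
\end{lemma}

\begin{proof}
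\emph{Step 1: parabolic points.} This step is classical; see \cite{ggs99}.
Write the surface locally as the graph of $F(x,y)$, and describe a direction by
its slope $s$. Then $\Sigma$ is given by
$\Phi:=F_{,xx}+2sF_{,xy}+s^2F_{,yy}=0$, and $X$ is a nonzero multiple of
\[
\Phi_{,s}(\partial_x+s\partial_y)-(\Phi_{,x}+s\Phi_{,y})\partial_s.
\]
The three functions $\Phi,\ \Phi_{,s},\ \Phi_{,x}+s\Phi_{,y}$ can be varied
independently by varying $F_{,xx},F_{,xy},F_{,xxx}$. By transversality, for an
open dense set of embeddings their differentials are independent at their common
zeros, and $b$ never vanishes. Then $dp\ne0$ on $\Sigma$ and the zeros of $X$
are nondegenerate. They are hyperbolic because $\Div_\omega X\ne0$ there.

The part of $\Sigma$ over $\{\kappa=0\}$ is given by $\Phi_{,s}=0$, and there
$\Phi_{,ss}\ne0$. So $X\Phi_{,s}\ne0$ on this part, except at the zeros of $X$.
Hence every nonconstant orbit contains an arc over $\{\kappa<0\}$.

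\emph{Step 2: good jets exist.} At a point with $\kappa<0$, choose unit vectors
$\bm e_1,\bm e_2$ in the asymptotic directions. Normalize the asymptotic
coordinates centered there to be arc length on the two axes. The values of
$\Theta_1,\Theta_2$ at the center are then analytic functions of a finite jet of
$\Br$. We claim that $\Theta=\Theta_1\Theta_2$ does not vanish identically on
the jets with a given $2$-jet. By analyticity and symmetry it suffices to
consider $\Theta_2$.

For a suitable $\ell\ne0$ the given $2$-jet is, after reparametrization, that of
\[
x\bm e_1+y\bm e_2+\ell\,(xy+\Ge G(x,y))\,\Bn,
\]
where $G$ is any function vanishing to third order at the origin. The normalized
coordinates are $(x,y)+O(\Ge)$, and the first family has slope
$-\frac\Ge2G_{,xx}+O(\Ge^2)$. Thus, with all derivatives,
\[
\beta_1=-\tfrac\Ge2G_{,xxx}+O(\Ge^2),\qquad
\beta_2=-\tfrac\Ge2G_{,yyy}+O(\Ge^2).
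\]
Since $\Theta_2$ is homogeneous in $(\beta_1,\beta_2)$, it is enough to find $G$
for which it is nonzero on the pair $\beta_1=G_{,xxx}$, $\beta_2=G_{,yyy}$. Take
\[
G=\sum_{j=0}^4\frac{x^j}{j!}e^{(j+1)y}
\]
minus its quadratic Taylor polynomial. Then $\beta_1=e^{4y}+xe^{5y}$ and
$\Wr_x(\beta_1,\beta_{1,y},E)=e^{9y}E_{,xx}$. Consequently
\[
(d_0,d_1,d_2,d_3)=e^{9y}\,(2\beta_{2,xxx},\ 5\beta_{2,xx},\ 4\beta_{2,x},\ \beta_2).
\]
At $x=0$ these are nonzero multiples of four different exponentials in $y$.
Hence $\Theta_2\ne0$.

\emph{Step 3: generically, every asymptotic arc contains good points.} Cover the
space of jets with $\kappa<0$ by countably many charts, in each of which
$\bm e_1,\bm e_2$ are analytic functions of the $2$-jet. Let $\partial_\tau$ be
the total derivative along one of these two vectors. Call the jet variables of
order at least three \emph{high}. Let $R$ be $\Theta$ or any of its iterated
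partial derivatives in the high variables. The jets at which
$R,\ \partial_\tau R,\ \partial_\tau^2R$ vanish and have independent
differentials form a submanifold of codimension three. By Thom's transversality
theorem, the jets of a residual set of embeddings avoid all these countably many
submanifolds.

Suppose that for such an embedding $\Theta$ vanishes along an arc tangent to
$\tau$. By Step 2 and analyticity, not all of the functions $R$ vanish along it.
So there is an $R$ that vanishes along the arc, while one of its first
derivatives in a high variable does not. Let $m\ge3$ be the largest order of
such a variable. Pick a point of the arc where the corresponding derivative is
nonzero.

Along the arc, the linearization of $R$ with respect to $\Br$ is a differential
operator $R'$ of order at most $m$. At the chosen point its order is exactly
$m$. Since $\tau$ depends only on the $2$-jet, the linearization of
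$\partial_\tau^jR$ equals $\partial_\tau^jR'$ up to terms of order at most
$j+1$. Its order at that point is therefore exactly $m+j$, for $j=0,1,2$. So the
three differentials are independent, a contradiction.

\emph{Step 4: openness.} Take an embedding with the properties of Steps 1
and~3. Choose small open discs around the zeros of $X$ that contain no
nonconstant complete orbit, for this or any nearby embedding. The orbit of every
point in the compact complement of the discs passes over a good point. This
property is open in the point and in the embedding. By compactness it holds for
all nearby embeddings.
\end{proof}

\subsection{Recurrent orbits}
From here on we follow Peixoto's scheme \cite{peix62}, as presented in
\cite[Chapter~4]{pame82}. The arguments have to be adapted, because a twist
always acts in four boxes at once.

A \emph{connection} is a nonconstant orbit that tends to saddles in both
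directions. Its \emph{left successor} is the unstable separatrix obtained by
turning left at its final saddle, and similarly on the right. A \emph{cycle} is
a periodic sequence of connections in which each is the left successor of the
previous one, or each is the right successor. An orbit is \emph{recurrent} if it
is neither constant nor closed, and lies in its own $\alpha$- and
$\omega$-limit sets.

We use the following classical facts about a smooth field with hyperbolic zeros
on a closed orientable surface. See \cite[Chapter~2]{abz96} and
\cite[Chapter~4]{pame82}.
\begin{enumerate}
\item[(F1)] Every $\alpha$- or $\omega$-limit set is a zero, is a closed orbit,
contains a cycle, or contains a recurrent orbit.
\item[(F2)] Every recurrent orbit meets a simple closed curve $\Gamma$
transverse to the field.
\item[(F3)] The first return map of such a curve $\Gamma$ has an open domain
and preserves orientation. The forward orbit of an endpoint of a component of
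the domain tends to a saddle without meeting $\Gamma$ again.
\end{enumerate}
For nearby embeddings in $\mathcal A$, we identify the components of $\Sigma$,
the zeros and the local separatrices by continuation.

\begin{lemma}
\label{lem:connect}
Let $\Br\in\mathcal A$, and let a component $\Sigma'$ of $\Sigma$ contain a
recurrent orbit.
\begin{enumerate}
\item[(i)] If $\Sigma'$ contains a zero, then an arbitrarily small twist
increases the total number of connections.
\item[(ii)] If $\Sigma'$ contains no zero, then it contains no closed orbit, and
an arbitrarily small twist creates one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be as in (F2), let $\Pi$ be its return map, and let $z\in\Gamma$ be
a point of the recurrent orbit. Let $Z$ be the union of $\Gamma$, the saddles,
all connections, and all arcs of separatrices that join a saddle to $\Gamma$
without meeting $\Gamma$ in between. It is compact and has finite length. The
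recurrent orbit has an arc over good points, and infinitely many other arcs
accumulating on that one. Hence it passes over a good point outside the
projection of $Z$. We twist in a square centered at this point and disjoint from
the projection of $Z$. All existing connections survive. Fix an arbitrarily
small $\Ge_0>0$.

If $\Pi$ is defined on all of $\Gamma$, it is a diffeomorphism. The orbits
through $\Gamma$ then form an open and closed set, so they fill $\Sigma'$, and
$\Sigma'$ has no zeros. Conversely, if $\Sigma'$ has no zeros, then $\Pi$ is
defined everywhere by (F3).

\emph{Case (ii).} The map $\Pi$ has a recurrent point that is not periodic, so
its rotation number $\varrho$ is irrational. In particular there is no closed
orbit. By Denjoy's theorem $\Pi(t)=t+\varrho$ in a suitable continuous
coordinate, which we take to increase to the left. After a left twist the lifted
return map satisfies $\Pi_{\Ge_0}\ge\Pi$, with strict inequality on a nonempty
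open set. Every orbit of $\Pi_{\Ge_0}$ enters this set, since otherwise it would
be an orbit of the rotation, and hence dense. By compactness and monotonicity
there is an $n$ with $\Pi_{\Ge_0}^n(t)>t+n\varrho$ for all $t$. So the rotation
number has strictly increased. By continuity it is rational for some
$\Ge\in(0,\Ge_0)$, and this gives a closed orbit.

\emph{Case (i).} We claim that there is no neighborhood of $z$ in $\Gamma$ on
which all forward iterates of $\Pi$ are defined. Otherwise let $I\ni z$ be the
component of the interior of the set where they are all defined. Since
$I\ne\Gamma$, it is an interval. Let $k\ge1$ be the least integer with
$\Pi^k(z)\in I$. The map $\Pi$ sends components into components. So
$\Pi^k(I)\subset I$, and the returns of $z$ to $I$ form the monotone sequence
$\Pi^{kn}(z)$. This contradicts recurrence. The same claim holds for backward
iterates.

Let $J\subset\Gamma$ be a short open arc around $z$. Let $k$ and $l$ be the
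largest integers for which $\Pi^k$ and $\Pi^{-l}$ are defined on all of $J$.
They tend to infinity as $J$ shrinks. By (F3) there are $y_+,y_-\in J$ such that
the forward orbit of $\Pi^k(y_+)$ and the backward orbit of $\Pi^{-l}(y_-)$
tend to saddles within $Z$. Take a closed arc $J'\subset J$ containing
$z,y_+,y_-$ in its interior.

The orbits running from $\Pi^{-l}(J')$ to $\Pi^k(J')$ define an immersion of the
rectangle $[0,1]\times J'$ in $\Sigma$, with the orbits as horizontal lines. If
$J$ is short enough, this strip crosses one of the boxes along its middle line.
We may also assume that its width there is smaller than the deflection produced
by a twist of size $\Ge_0$. No connection meets the boxes, so $y_-\ne y_+$. We
call the direction from $y_-$ to $y_+$ upward, and twist in that direction.

Pull $X_\Ge$ back to the rectangle, for $0\le\Ge\le\Ge_0$. On the vertical sides
the field is unchanged, because $\Gamma$ misses the boxes. Follow the orbit of
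$(0,y_-)$. Its height is nondecreasing. There are no zeros in the rectangle, so
by the Poincar\'e--Bendixson theorem the orbit leaves it. Thus exactly one of
the following happens:
\begin{enumerate}
\item[(a)] the orbit reaches the side $\{1\}\times J'$ below $y_+$;
\item[(b)] it rises above the height $y_+$ before leaving the rectangle;
\item[(c)] it reaches the point $(1,y_+)$.
\end{enumerate}
Conditions (a) and (b) are open in $\Ge$. We have (a) for $\Ge=0$, and (b) for
$\Ge=\Ge_0$ by the choice of $J$. So (c) holds for some intermediate $\Ge$. This
gives a connection, which is new because it meets a box.
\end{proof}

\subsection{Proof of Theorem~\ref{th:MS}}
A \emph{trap} is a closed transversal segment on which a continuous return map
is defined, with values in the interior of the segment. Every orbit that meets a
trap tends to a closed orbit. An unstable separatrix is \emph{captured} if it
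meets a trap or tends to a sink. Traps and captured separatrices persist under
small perturbations, and a connection is never captured.

Fix a small nonempty open subset of $\mathcal A$. For each embedding in it, add
the number of captured separatrices to the number of components of $\Sigma$ that
contain a trap or the $\iota$-image of a trap. This sum is bounded and lower
semicontinuous. Let $\CV$ be the nonempty open set on which it is maximal. A
sufficiently small perturbation of a member of $\CV$ cannot add a separatrix or
a component to this count. We will find a Morse--Smale embedding in $\CV$.

\medskip
\emph{Step 1. For every embedding in $\CV$ there are no cycles, every unstable
separatrix that tends to a closed orbit is captured, and every component
containing a closed orbit is counted.}

Consider a closed orbit or a cycle. Choose a point of it over a good point, and
a transversal shortly after that point. Let $y$ be a coordinate on the
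transversal that vanishes on the closed orbit or cycle. Take it positive on a
side where the return map $\Pi$ is defined, say the left. Then $\Pi$ is
increasing for small $y>0$, and $\Pi(0+)=0$. For a cycle, $\Pi$ is the
composition of the transition maps along the connections and past the saddles.
Fix a small $y_0>0$.

Suppose first that $\Pi(y_0)<y_0$. Make a small left twist at the good point.
The orbit of $y_0$ still returns below $y_0$. The orbits starting in $(0,y_0)$
stay between this orbit and the old closed orbit or cycle, because $X_\Ge$ never
points to the right of $X$. So they return as well. In the case of a closed
orbit, $[0,y_0]$ is now a trap. It captures any separatrix that previously
spiraled to the closed orbit from the left. In the case of a cycle, the
separatrix on which we twisted now meets the transversal at a small $y_\Ge>0$.
All orbits starting in $(0,y_0]$ return to the left of it. So $[y_\Ge,y_0]$ is a
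trap, and this separatrix is newly captured.

If $\Pi(y_0)>y_0$, we apply the same argument to the $\iota$-image, whose return
map is $\Pi^{-1}$. If $\Pi(y_0)=y_0$, we first make a small right twist on the
closed orbit through $y_0$, in a square that misses the projection of the given
closed orbit or cycle. This is possible because the two projections have no arc
in common. We are then in the first case.

The three assertions now follow from the maximality of the count. For the
second, note that $\Pi(y_0)<y_0$ on the side from which the separatrix
approaches.

\medskip
\emph{Step 2. No embedding in $\CV$ has a connection.}

The number of connections is bounded on $\CV$. Choose an embedding for which it
is maximal. By Lemma~\ref{lem:connect}(i) there are no recurrent orbits in the
components that contain zeros. By (F1) and Step 1, every unstable separatrix is
then either captured or a connection.

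Suppose there is a connection, and pass repeatedly to left successors. Since
there are no cycles, we reach a connection whose left successor is captured.
Make a small left twist on this connection. The perturbed separatrix arrives
near the final saddle strictly to the left of the stable separatrix. It turns
left and follows the successor into the same trap or sink. So it is newly
captured, which is impossible. The maximal number of connections is therefore
zero.

\medskip
\emph{Step 3. No embedding in $\CV$ has a recurrent orbit.}

In a component with zeros this follows from Step 2 and
Lemma~\ref{lem:connect}(i). Suppose that a component without zeros has a
recurrent orbit. By Lemma~\ref{lem:connect}(ii) it has no closed orbit, so it is
not counted. After an arbitrarily small twist it has a closed orbit, and is then
counted by Step 1. This is impossible.

\medskip
\emph{Step 4. For some embedding in $\CV$ all closed orbits are hyperbolic.}

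Let $\CV_n$ consist of the embeddings in $\CV$ with no neutral closed orbit of
period at most $n$. Closed orbits of bounded period stay away from hyperbolic
zeros, and a limit of neutral ones is neutral. So $\CV_n$ is open. Also, for
each $\Br\in\CV$ the union of the neutral orbits of period at most $n$ is
compact.

Choose finitely many left twists such that each of these orbits crosses the
interior of one of their boxes. Let $\Bet$ be the sum of the corresponding
fields $\phi\Br_{,xy}$, and let $\Pi_\Ge$ be the return map for $\Br+\Ge\Bet$
near one of the orbits. Because the orbit is neutral, the sign of
$\partial_\Ge\Pi_\Ge$ there does not depend on the choice of the transversal or
of its leftward coordinate. This derivative is linear in $\Bet$, so it is
positive by Lemma~\ref{lem:twist}. The nearby solutions of $\Pi_\Ge(y)=y$
therefore form a smooth graph $\Ge=\Ge(y)$, and the neutral ones are the
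critical points of $\Ge(y)$. By compactness, finitely many such graphs account
for all neutral orbits of period at most $n$ when $\Ge$ is small. Sard's theorem
gives arbitrarily small $\Ge$ with $\Br+\Ge\Bet\in\CV_n$. So $\CV_n$ is dense in
$\CV$, and $\bigcap_n\CV_n\neq\emptyset$ by Baire's theorem.

\medskip
By Steps 2--4 and (F1), the field $X$ is Morse--Smale for every embedding in
$\bigcap_n\CV_n$. Since $\mathcal A$ is dense, Theorem~\ref{th:MS} follows.
\qed

\section{Proof of Theorem~\ref{th:ansatz}}
\label{sec:6}
The test field is a wrinkle of width $1/N$ along a curve in the interior of $S$.
In case (i) the curve is any short arc, in case (ii) it is an asymptotic arc in
$\{\kappa<0\}$, and in case (iii) it is the neutral closed line. Take
coordinates $(x,y)$ in which the curve is $\{y=0\}$, with $x$ periodic in case
(iii). In terms of the covariant components $W=(W_1,W_2)$,
\[
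(2\gamma_{12},\gamma_{22})=(\partial_y+\mathcal B)W+w\,(2b_{12},b_{22}),\qquad
\gamma_{11}=W_{1,x}-\Gamma_{11}^kW_k+wb_{11},
\]
where $\mathcal B$ is a first-order matrix operator that differentiates only in
$x$.

Fix a nonzero $\theta\in C_c^\infty(-1,1)$ and a smooth nonzero function $f(x)$,
compactly supported in cases (i) and (ii). Put $Y=f\cdot(2b_{12},b_{22})$ and
\[
w=f(x)\theta''(Ny),\qquad
W=-\frac{\theta'(Ny)}{N}\,Y+\frac{\theta(Ny)}{N^2}\,(\partial_y+\mathcal B)Y.
\]
Then
\begin{equation}
\label{layer}
(2\gamma_{12},\gamma_{22})=N^{-2}\theta(Ny)(\partial_y+\mathcal B)^2Y.
\end{equation}
We claim that $\gamma_{11}=O(N^{-j})$, with $j=0,1,2$ in cases (i), (ii), (iii)
respectively. In case (i) this is clear. In case (ii) it follows from
$b_{11}(x,0)=0$.

In case (iii) we must choose the coordinates and $f$ with care. The asymptotic
lines close to the curve satisfy $y'=k(x)y+O(y^2)$, and neutrality means that
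$k$ has mean zero. Replacing $y$ by $y\exp(-\int_0^xk)$, we may assume that
$k=0$. Then $b_{11}=O(y^2)$. We have
\[
\sqrt{\det g}\;Lw=\partial_i(B^{il}\partial_lw),\qquad
B^{22}=\frac{b_{11}}{\sqrt{\det g}},\qquad
B^{12}=-\frac{b_{12}}{\sqrt{\det g}}.
\]
The function $m(x)=B^{12}(x,0)$ does not vanish, since $\kappa<0$. On the
support of $w$,
\[
\sqrt{\det g}\;Lw=N\theta'''(Ny)\,(2mf'+m'f)+O(1).
\]
We take $f=|m|^{-1/2}$, which is periodic. Then $Lw=O(1)$, and (\ref{gauss})
gives $\CD\gamma=O(1)$.

On the other hand, Taylor expansion gives
\[
\gamma_{11}=N^{-1}F(x,Ny)+N^{-2}\widetilde F(x,Ny,1/N),
\]
with smooth $F,\widetilde F$ that are compactly supported in the second variable
$s=Ny$. The second-order part of $\CD\gamma$ is
$(\gamma_{11,yy}-2\gamma_{12,xy}+\gamma_{22,xx})/\det g$. Together with
(\ref{layer}) this gives $\CD\gamma=NF_{,ss}/\det g+O(1)$. Hence $F_{,ss}=0$,
and so $F=0$. This proves the claim.

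The field $\Bv=W+w\Bn$ is supported in a strip of width $2/N$. Therefore
\[
\|\gamma(\Bv)\|_0^2\le CN^{-2j-1},\qquad\|\Bv\|_2^2\le CN^3,\qquad
\|d\Bv\|_0^2\ge cN.
\]
Choose $N=h^{-1/(j+2)}$, so that $hN\to0$. Let $\Bu$ be the Kirchhoff--Love
extension of $\Bv$. If $S=M$, we subtract a rigid motion from it to obtain a
member of $V_h$. By (\ref{KL}) and (\ref{modA}),
\[
K(\CC_h)\le C(N^{-2j-2}+h^2N^2)\le Ch^{(2j+2)/(j+2)}.
\]
For $j=0,1,2$ the exponents are $1$, $4/3$ and $3/2$. \qed

\end{document}
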